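\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sh}{\widehat{\Sigma}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\eps}{\varepsilon}

\title{Sharp curvature bounds for embedded minimal surfaces in the $3$-ball and the $3$-sphere in terms of their topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the second fundamental form of an embedded free boundary minimal surface in the unit three-ball, with genus $g$ and $b$ boundary components, is bounded by $\exp\big((\frac12+o(1))(2g+b)\big)$. For a closed embedded minimal surface in the round three-sphere the bound is $\exp\big((\frac14+o(1))g\big)$. Both exponents are optimal, and surfaces which attain them converge to a doubled equator. We also obtain a bound exponential in the genus in every closed three-manifold of positive Ricci curvature. This gives the sharp quantitative form of the compactness theorem of Choi-Schoen, and of that of Fraser-Li in the ball.
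\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The general framework}

A free boundary minimal surface in the closed unit ball $\B^3\subset\R^3$ is a minimal surface which meets $\partial\B^3$ orthogonally along its boundary. Kapouleas-Wiygul \cite{KW} found the first nonflat embedded examples with connected boundary by tripling the equatorial disc. Carlotto-Franz-Schulz \cite{CFS} then obtained connected boundary with any genus, and Karpukhin-Kusner-McGrath-Stern \cite{KKMS} realized every orientable topological type. There has also been much progress in genus zero. Parise-Zhu \cite{PZ} and Chodosh-Gianocca \cite{CG} proved that the critical catenoid is the only embedded annulus, and \cite{CG} shows that all embedded examples of genus zero have first Steklov eigenvalue one.

For an arbitrary topological type the main structural result is compactness. Choi-Schoen \cite{CS} proved that closed embedded minimal surfaces of genus $g$ in a closed three-manifold of positive Ricci curvature satisfy $|A|\le C(g)$, where $A$ is the second fundamental form. Fraser-Li \cite{FL} proved the free boundary counterpart. Both proofs begin with an area bound linear in the topology, but they reach the curvature bound by contradiction, with the topology held fixed. They therefore give no information on the growth of $C(g)$.

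Gluing constructions show that the growth is at least exponential. The surface of genus $m-1$ in \cite{KW} has half-catenoidal bridges with waist comparable to $m^{-1}e^{-m/2}$. Exponentially small bridges also occur in the doublings of the disc by Folha-Pacard-Zolotareva \cite{FPZ}, of the Clifford torus by Kapouleas-Yang \cite{KY}, and of the equatorial two-sphere by Kapouleas \cite{Kap} and Kapouleas-McGrath \cite{KM}. In each case the waist is determined by a matching equation for a highly symmetric configuration. It is natural to ask whether other surfaces can have still smaller necks, for example through a hierarchy of many scales or through many layers of very different thickness.

In this article we show that they cannot, even at the level of the constant in the exponent. We know of no earlier curvature bound with explicit dependence on the topology which applies to all embedded surfaces. The closest quantitative results known to us are those of Karpukhin-McGrath-Stern \cite{KMS}, who study the large topology asymptotics of the symmetric eigenvalue optimizers of \cite{KKMS}.

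\subsection*{Brief discussion of the results}

We write $|\Sigma|$ for the area of $\Sigma$. The following is contained in Theorem \ref{main} and the discussion after its proof.

\begin{theorem}[Main Theorem]
\label{intro}
Let $\eps>0$.
\begin{enumerate}[(i)]
\item Every compact embedded free boundary minimal surface in $\B^3$ with genus $g$ and $b$ boundary components satisfies
\[
\sup|A|\le C(\eps)\exp\Big(\big(\tfrac12+\eps\big)(2g+b)\Big).
\]
\item Every closed embedded minimal surface of genus $g$ in the round $\Sph^3$ satisfies
\[
\sup|A|\le C(\eps)\exp\Big(\big(\tfrac14+\eps\big)g\Big).
\]
\item If $M$ is a closed oriented three-manifold with $\Ric\ge2$, then every closed oriented embedded minimal surface $\Sigma\subset M$ of genus $g$ satisfies
\[
\sup|A|\le C(M,\eps)\exp\Big(\big(\tfrac{2\pi}{|\Sigma|}+\eps\big)g\Big),
\qquad\text{and in particular}\qquad \sup|A|\le e^{C(M)(g+1)}.
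\]
\end{enumerate}
The constants $\frac12$ and $\frac14$ cannot be lowered. A sequence of surfaces which attains either of them in the limit converges as varifolds, after rotations, to the equatorial disc or sphere with multiplicity two.
\end{theorem}

\begin{remark}
The same bounds control the reciprocal of the distance between different sheets, and the reciprocal of the volume on either side of the surface. The last bound in (iii) holds without the orientability assumptions, by passing to the universal cover of $M$. Our treatment of the boundary uses inversion in the sphere, so we do not cover the general convex boundaries allowed in \cite{FL}.
\end{remark}

\begin{remark}
The proof also gives a partial converse to the doubling and stacking constructions. Suppose that the curvature is exponentially large in the topology at even one point. Then the area is bounded, and a second sheet passes exponentially close to most points of the surface (of its boundary, in the case of the ball). See Propositions \ref{thin} and \ref{balance}.
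\end{remark}

\subsection*{Outline of the approach}

We measure the local scale of the surface by the radius $e^{-f}$ of the largest balls tangent to it on both sides which it does not enter. Let $T=\max f$ and let $\beta$ be the first Betti number. We may assume that $T$ is large and $\beta=O(T)$. The argument has four steps.

First we bound the Dirichlet energy of $f$ by $C(\beta+1)$. For this we integrate the noncollapsing inequality of Andrews \cite{And}, Andrews-Langford-McCoy \cite{ALM} and Brendle \cite{Br2}. Parise-Zhu \cite{PZ} note that its boundary term seems too weak for a maximum principle argument in the ball. It is good enough for an integral estimate once the inverted surface is included.

Second we show that the smallest scale spreads: $f=(1-o(1))T$ on most of the surface. The energy bound alone would allow $f$ to drop by a multiple of $T$ across the $T$ logarithmic scales around its maximum. The monotonicity formula shows that at most of these scales the energy is concentrated on a small set, and this reduces the drop to $o(T)$.

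Third we show that the region where the curvature is close to its largest possible order $e^T$ has capacity at most about $2\pi\beta/T$.

Finally, outside this region the distance to the nearest other sheet is a positive supersolution of an eigenvalue problem, as in Frankel's theorem \cite{Fr}. This forces the same capacity to be at least about $2|\Sigma|$. (The logarithm of a separation function is used in a related way by Bamler-Kleiner \cite{BK}.) Hence $T\le(1+o(1))\pi\beta/|\Sigma|$, which may be viewed as the matching equation of the doubling constructions turned into a universal inequality. The presence of two close sheets also makes $|\Sigma|$ asymptotically at least twice the area of the equator.

\subsection*{Organization of the presentation}

In Section \ref{S:not} we fix notation and recall known estimates. In Section \ref{S:ins} we define $f$ and bound its energy. In Section \ref{S:prop} we prove that the smallest scale spreads. In Section \ref{S:cap} we estimate the capacity of the region of high curvature from above, and in Section \ref{S:sep} from below. In Section \ref{S:main} we state and prove the main theorem and discuss its sharpness.

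\section{Notation and conventions}
\label{S:not}

We treat two settings at once. In the \emph{ball case} $M=\B^3\subset\R^N$ with $N=3$, and $\Sigma$ is a compact, connected, properly embedded free boundary minimal surface. In the \emph{closed case} $M$ is a closed oriented three-manifold with $\Ric\ge2$, isometrically embedded in some $\R^N$ (in the standard way if $M=\Sph^3$), and $\Sigma$ is a closed, connected, oriented, embedded minimal surface. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $M$.

We write $\nu$ for a unit normal of $\Sigma$ in $M$, $A(X,Y)=\ip{D_XY}{\nu}$, $\lambda_1=-\lambda_2$ for the principal curvatures, and $k=|\lambda_i|=|A|/\sqrt2$. The first Betti number $\beta$ is $2g+b-1$ in the ball case and $2g$ in the closed case. Balls in $\R^N$ are denoted by $B_r(x)$ and intrinsic balls in $\Sigma$ by $D_r(x)$. In the ball case the outward conormal is the position vector $x$, which is a principal direction, and $\partial\Sigma$ has geodesic curvature $1$. In particular shortest paths in $\Sigma$ are geodesics.

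Let $\mm$ be arclength on $\partial\Sigma$ in the ball case, and twice the area measure in the closed case. By the divergence theorem applied to $ux$ in the ball case, and trivially in the closed case,
\begin{equation}
\label{trace}
\mm(\Sigma)=2|\Sigma|,\qquad \int u\,d\mm\le\int_\Sigma(2u+|\nabla u|)\quad\text{for Lipschitz }u\ge0.
\end{equation}
In the closed case the first nonzero Laplace eigenvalue is at least $1$ by \cite{CW}, so $|\Sigma|\le8\pi(g+1)$ by \cite{YY}. In the ball case the first nonzero Steklov eigenvalue is at least $\frac12$ and $\mm(\Sigma)\le4\pi(g+b)$ by \cite{FL}. Together with monotonicity and the Gauss-Bonnet theorem these give
\begin{equation}
\label{known}
c\le|\Sigma|\le C(\beta+1),\qquad\int_\Sigma k^2\le2\pi\beta+C|\Sigma|,
\end{equation}
and, with $\bar u$ the $\mm$-average of $u$,
\begin{equation}
\label{poinc}
\int(u-\bar u)^2\,d\mm+\int_\Sigma(u-\bar u)^2\le C\int_\Sigma|\nabla u|^2.
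\end{equation}
In the ball case the second term is estimated by applying the divergence theorem to $(u-\bar u)^2x$.

In the closed case we set $\Sh=\Sigma$. In the ball case we write $x^*=x/|x|^2$ and set
\[
\Sh=\Sigma\cup\{x^*:x\in\Sigma\setminus\{0\}\}.
\]
The principal curvatures at $x^*$ are $|x|^2\lambda_i+2\ip{x}{\nu}$, and $\ip x\nu=0$ on $\partial\Sigma$. Hence $\Sh$ is a piecewise smooth, embedded $C^{2,1}$ surface without boundary. Functions on $\Sigma$, such as $k$, are extended to $\Sh$ by $u(x^*)=u(x)$. Within distance $1$ of $\Sigma$ the inversion is uniformly bi-Lipschitz, and the mean curvature of $\Sh$ satisfies $|H|\le C$ and $|\nabla H|\le Ck$.

In both cases, then, the mean curvature vector of $\Sh$ in $\R^N$ is bounded by $C$ within distance $1$ of $\Sigma$. The monotonicity formula gives
\begin{equation}
\label{ratio}
|\Sh\cap B_r(x)|\le C|\Sigma|r^2\qquad(x\in\Sigma,\ r\le1).
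\end{equation}

We use Green's formula in the following form. Let $u$ be locally semiconvex on an open set $U\subset\Sigma$, and let $\Delta u$ be its almost everywhere defined Laplacian, which is at most the distributional one. Suppose that the upper limit of $\ip{x}{\nabla u}$ at each point of $U\cap\partial\Sigma$ is at most $a$, a bounded function. Then for Lipschitz $\chi\ge0$ with compact support in $U$,
\begin{equation}
\label{green}
\int_\Sigma\big(\chi\,\Delta u+\ip{\nabla\chi}{\nabla u}\big)\le\int_{\partial\Sigma}\chi\,a.
\end{equation}
In the ball case this follows on multiplying $\chi$ by $\min\{1,(1-|x|)/t\}$ and letting $t\to0$.

\begin{lemma}[The logarithm of the curvature]
\label{logk}
If $\chi\ge0$ is Lipschitz on $\Sigma$ and vanishes where $k<1$, then
\[
\int_\Sigma\ip{\nabla\chi}{\nabla\log k}\le C\int_\Sigma\big(\chi k^2+|\nabla\chi|\big).
\]
\end{lemma}

\begin{proof}
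By the Codazzi equation the Hopf differential $Q$ satisfies $|\bar\partial Q|\le C$, and $\bar\partial Q=0$ in the ball case. Where $k>0$ we therefore have $\Delta\log k=2K+\dv Y$. Here $K$ is the Gauss curvature, and the vector field $Y$ corresponds to a multiple of $\operatorname{Re}(\bar\partial Q/Q)$, so $|Y|\le C/k$. In the ball case $Y=0$. If $t$ is a unit tangent to $\partial\Sigma$, then $(\nabla_xA)(t,t)=(\nabla_tA)(t,x)=-2A(t,t)$, so the outward derivative of $\log k$ is $-2$. Now integrate by parts and use $-K\le k^2+C$.
\end{proof}

\section{The inscribed curvature}
\label{S:ins}

\begin{defn}
\label{deff}
For $x\in\Sigma$ and $y\in\Sh\setminus\{x\}$ let
\[
Z(x,y)=\frac{2\ip{y-x}{\nu(x)}}{|y-x|^2},\qquad\mu(x)=\sup_y|Z(x,y)|,
\]
and define
\[
F=\max\{\mu,2k,1\},\qquad f=\log F,\qquad T=T(\Sigma)=\sup_\Sigma f.
\]
A point $y$ at which the supremum $\mu(x)$ is attained is called a \emph{contact point} for $x$.
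\end{defn}

\subsection*{Pointwise estimates}

Tangent balls at a single point already give a regularity scale, whatever the area and topology. The auxiliary function in the next proof is modeled on the universal superharmonic functions of Collin-Kusner-Meeks-Rosenberg \cite{CKMR}.

\begin{lemma}[The graphical scale]
\label{graph}
For every $x\in\Sigma$ the set $\Sh\cap B_{c/F(x)}(x)$ is a single graph over a domain in $T_x\Sigma$, with slope at most $\frac1{10}$, on which $|A|\le CF(x)$ and $|\nabla A|\le CF(x)^2$.
\end{lemma}

\begin{proof}
Translate $x$ to the origin and dilate by $F(x)\ge1$. For $y\in\Sh$ let $r=|y|$, let $z$ be the component of $y$ orthogonal to $T_x\Sigma$ in $\R^N$, and let $e=|\nabla z|$. In $B_1$ the mean curvature vector is bounded by $C$. Moreover $|z|\le Cr^2$, by the definition of $\mu$ and the smoothness of $M$. The component of $y$ normal to $\Sh$ thus satisfies $|y^\perp|\le er+Cr^2$. Direct computation gives
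\[
\Delta\log r\le3\frac{|y^\perp|^2}{r^4}+C\le C\Big(\frac{e^2}{r^2}+1\Big),\qquad
\Delta\frac{|z|^2}{r^2}\ge\frac{e^2}{r^2}-C,\qquad\Delta r\ge\frac1r-C.
\]
Let $\delta>0$ be small and $\Lambda$ large, and put $\varrho=r\exp(-\Lambda|z|^2/r^2-r)\le r$. For $r$ small in terms of $\Lambda$ and $\delta$ we have
\[
\Delta\log\varrho\le-\frac{\Lambda e^2}{2r^2},\qquad\varrho\ge\tfrac23r,\qquad|\nabla\varrho|^2\ge1-\delta-Ce^2 .
\]
The last inequality holds because $\nabla\varrho=\nabla r+O(\Lambda r)$.

The flux of $\nabla\log\varrho$ through small circles about the origin tends to $2\pi$. Testing the first inequality on $\Sh\cap B_{2R}$ with $\chi=(1-\varrho^2/R^2)_+$, where $R=R(\Lambda,\delta)$ is small, we obtain
\[
\frac\Lambda2\int\frac{\chi e^2}{r^2}+\frac2{R^2}\int_{\{\varrho<R\}}|\nabla\varrho|^2\le2\pi.
\]
On $B_{(1-\delta)R}$ we have $\chi\ge\delta$. If $\Lambda\delta\ge4C$, it follows that $|\Sh\cap B_{(1-\delta)R}|\le\pi R^2/(1-\delta)$. For $\delta$ small, Allard's theorem \cite{All} shows that $\Sh$ is a $C^{1,1/2}$ graph with uniform bounds in a ball of definite radius. The remaining bounds follow from Schauder estimates for the minimal surface equation on $\Sigma$, with the orthogonality condition along $\partial\Sigma$.
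\end{proof}

\begin{lemma}[First derivatives]
\label{lip}
The function $f$ is Lipschitz, and $|\nabla f|\le CF$ and $|\nabla k|\le CF^2$ almost everywhere. On the open set $W=\{\mu>\max(2k,1)\}$ the function $f$ is locally semiconvex. Every $x\in W$ has a contact point, and each of its contact points $y$ satisfies $c/\mu\le|y-x|\le2/\mu$.
\end{lemma}

\begin{proof}
Since $\Sh$ is embedded and $C^2$, we have $\mu\ge k$ and $\limsup_{x',y\to x}|Z(x',y)|\le k(x)$. Near a point where $\mu=k$ we therefore have $F=\max\{2k,1\}$. Near a point where $\mu>k$, the function $\mu$ is the maximum of the smooth functions $\pm Z(\cdot,y)$, with $y$ in a compact set away from that point. This proves the qualitative statements. The bound on $\nabla k$ is part of Lemma \ref{graph}.

Let $y$ be a contact point for $x\in W$, and choose the sign of $\nu$ so that $Z(x,y)=\mu$. Clearly $|y-x|\le2/\mu$. On the graph of Lemma \ref{graph} we have $|Z(x,y)|\le k(x)+C\mu^2|y-x|$. As $k(x)<\mu/2$, this gives $|y-x|\ge c/\mu$. Put $w=y-x$ and $w_i=\ip w{e_i}$, where $e_1,e_2$ is a principal frame at $x$. Then
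\begin{equation}
\label{dZ}
\partial_iZ(\cdot,y)=\frac{2(\mu-\lambda_i)w_i}{|w|^2}+O(1)\qquad\text{at }x,
\end{equation}
with no error term in the ball case. Where $\mu$ is differentiable this equals $\mu_i=\partial_i\mu$. Hence $|\nabla\mu|\le C\mu^2$ on $W$.
\end{proof}

\begin{lemma}[The noncollapsing inequality]
\label{noncol}
There is $\Lambda_0=\Lambda_0(M)\ge2$ such that, almost everywhere on $W_0=\{F>\Lambda_0(k+1)\}\subset W$,
\[
\Delta f\ge\tfrac13|\nabla f|^2-2k^2-C.
\]
In the ball case the upper limit of $\ip x{\nabla f}$ at each point of $W_0\cap\partial\Sigma$ is nonpositive.
\end{lemma}

\begin{proof}
Let $x\in W_0$ be an interior point at which $\mu$ is twice differentiable. We keep the notation of \eqref{dZ}. Since $\mu>2k$, it suffices to prove
\begin{equation}
\label{alm}
\Delta f\ge\sum_i\frac{\mu+\lambda_i}{\mu-\lambda_i}(\partial_if)^2-2k^2-C .
\end{equation}

Suppose first that a contact point $y$ lies in the interior of $\Sigma$. We follow the computation in \cite{ALM,Br2}. The function $\Phi(x,y)=\frac12\mu(x)|w|^2-\ip w{\nu(x)}$ is nonnegative and vanishes at our pair of points. Let $\mathcal R$ be the reflection of $\R^N$ in $w^\perp$. Stationarity in $y$ says that $\mathcal R\nu=\nu-\mu w$ is orthogonal to $T_y\Sigma$. The orthonormal vectors $\mathcal Re_1,\mathcal Re_2,\mathcal R\nu$ have components $O(|w|)$ normal to $T_yM$, and $|w|\le2/\Lambda_0$ is small. So $T_y\Sigma$ has an orthonormal basis $e_1',e_2'$ within $O(|w|^2)$ of the projections of $\mathcal Re_1,\mathcal Re_2$ to $T_yM$. It satisfies
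\[
\ip w{e_i'}=-w_i+O(|w|^3),\qquad\ip{e_i}{e_i'}=1-2w_i^2/|w|^2+O(|w|^2).
\]
The mean curvature vector of $\Sigma$ in $\R^N$ is normal to $M$, and $\ip w{\Delta\nu}=-2k^2\ip w\nu+O(|w|+k|w|^2)$. Write $\approx$ for equality up to $O(|w|+\mu|w|^2)$, which is $O(\mu|w|^2)$ by Lemma \ref{lip}. Using \eqref{dZ} we find
\begin{align*}
\Delta_x\Phi&\approx\tfrac12|w|^2(\Delta\mu+2k^2\mu)-2\sum_i\mu_iw_i+2\mu,\qquad\qquad\Delta_y\Phi\approx2\mu,\\
\sum_i\partial_{e_i}\partial_{e_i'}\Phi&\approx\sum_i\big(\mu_i\ip w{e_i'}-(\mu-\lambda_i)\ip{e_i}{e_i'}\big)\approx-2\mu .
\end{align*}
The second derivatives of $\Phi$ in the directions $(e_i,e_i')$ are nonnegative. Adding them and using \eqref{dZ} again gives
\[
\Delta\mu+2k^2\mu\ge2\sum_i\frac{\mu_i^2}{\mu-\lambda_i}-C\mu,
\]
which is \eqref{alm}. This settles the closed case.

In the ball case put $q(y)=\Phi(x,y)$, a quadratic polynomial which is nonnegative on $\Sh$. It satisfies the identity
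\begin{equation}
\label{inv}
|y|^2q(y^*)=q(y)+\gamma\,(1-|y|^2),\qquad\gamma=\tfrac12\mu(x)(1-|x|^2)-\ip x{\nu(x)}.
\end{equation}
Taking $y=x$ shows that $\gamma\ge0$ at every interior point $x$ (at the origin this is trivial).

Suppose that $\gamma>0$. Then $q>0$ on $\Sh\setminus\Sigma$. At a zero $y\in\partial\Sigma$ of $q$, differentiating \eqref{inv} radially gives $\ip{y}{Dq(y)}=\gamma\ne0$. This is impossible, because the radial direction is tangent to $\Sh$ and $q|_{\Sh}$ has a minimum at $y$. So the contact point is interior to $\Sigma$, and \eqref{alm} holds.

Suppose instead that $\gamma=0$. Put $s=\frac12(1-|x|^2)$ and $\mu_0=\ip x\nu/s$, so that $\mu_0$ touches $\mu$ from below at $x$. We have $\Delta s=-2$ and $\Delta\ip x\nu=-2k^2\ip x\nu$. With $x_i=\ip x{e_i}$ this gives
\[
\partial_i\log\mu_0=\frac{x_i}s\Big(1-\frac{\lambda_i}{\mu_0}\Big),\qquad
\Delta\log\mu_0=-2k^2+\frac2s+\sum_i\frac{x_i^2}{s^2}\Big(1-\frac{\lambda_i^2}{\mu_0^2}\Big),
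\]
and \eqref{alm} follows again.

Finally, let interior points tend to $x\in W_0\cap\partial\Sigma$. By the lower bound in Lemma \ref{lip}, their inverses are eventually not contact points. So $\gamma>0$ for them, and their contact points lie in $\Sigma$. Every limit of $\nabla\mu$ is thus given by \eqref{dZ} for a contact point $y\in\Sigma$ of $x$. Its component in the principal direction $x$ has the sign of $\ip{y-x}{x}\le0$.
\end{proof}

\subsection*{The energy estimate}

\begin{prop}[The energy of the logarithmic scale]
\label{energy}
For every Lipschitz function $\varphi$ on $\Sigma$,
\[
\int_\Sigma\varphi^2|\nabla f|^2\le C\int_\Sigma\big(|\nabla\varphi|^2+\varphi^2(k^2+1)\big).
\]
In particular $\int_\Sigma|\nabla f|^2\le C(\beta+1)$.
\end{prop}

\begin{proof}
Let $\xi=\min\big\{1,\big(\frac F{\Lambda_0(k+1)}-2\big)_+\big\}$, which has compact support in $W_0$. Where $\xi<1$ we have $F\le C(k+1)$, so $|\nabla f|+|\nabla\xi|\le C(k+1)$ there by Lemma \ref{lip}. Lemma \ref{noncol} and \eqref{green} with $\chi=\varphi^2\xi^2$ give
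\[
\frac13\int\varphi^2\xi^2|\nabla f|^2\le\int\varphi^2(2k^2+C)+2\int|\varphi\xi|\,|\nabla(\varphi\xi)|\,|\nabla f|.
\]
The first claim follows by absorbing the last term and adding the integral over $\{\xi<1\}$. For the second, take $\varphi=1$ and use \eqref{known}.
\end{proof}

\section{Propagation of the smallest scale}
\label{S:prop}

In this section and the next two we consider a sequence of surfaces $\Sigma$ in a fixed $M$ such that
\begin{equation}
\label{seq}
T\to\infty\quad\text{and}\quad\beta\le C_0T\quad\text{for some constant }C_0.
\end{equation}
We suppress the index, and we discard finitely many terms whenever convenient. We fix $\eps\in(0,\frac1{10})$ and from now on allow constants to depend on $C_0$ and $\eps$. By \eqref{known} and Proposition \ref{energy},
\begin{equation}
\label{OT}
\int_\Sigma\big(1+k^2+|\nabla f|^2\big)\le CT.
\end{equation}

\begin{prop}[The smallest scale is the typical one]
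\label{spread}
Along the sequence, $\mm\{f<(1-2\eps)T\}\to0$.
\end{prop}

\begin{proof}
Choose $p\in\Sigma$ with $f(p)=T$. On $\Sh$ we define
\[
r=|x-p|,\qquad h=\ip{x-p}\nu,\qquad\omega=\frac{(f-(1-\eps)T)_+}{\eps T}\in[0,1],\qquad
\Theta(R)=\frac1{R^2}\int_{\Sh\cap B_R(p)}\omega^4 .
\]
We will show that
\begin{equation}
\label{goal}
\Theta(T^{-1/4})\ge1.
\end{equation}
This implies $\int_\Sigma\omega^2\ge cT^{-1/2}$. If $\bar f\le(1-\eps)T$, then \eqref{poinc} and \eqref{OT} would give $\int_\Sigma\omega^2\le C/T$, a contradiction. So $\bar f>(1-\eps)T$, and the proposition follows from \eqref{poinc} and Chebyshev's inequality.

\emph{Step 1: weighted monotonicity.} By Lemmas \ref{graph} and \ref{lip} we have $f\ge T-C$ on $\Sh\cap B_{ce^{-T}}(p)$, and so $\Theta(ce^{-T})>3$. Suppose that \eqref{goal} fails along a subsequence. Then there are radii $ce^{-T}<R_1<R_2<T^{-1/4}$ with
\[
\Theta(R_1)=3,\qquad\Theta(R_2)=1,\qquad\Theta\le3\text{ on }[R_1,R_2].
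\]
Unmarked integrals below are over $\Sh\cap B_{R_2}(p)$. With $\bar r=\max\{r,R_1\}$ we have
\begin{equation}
\label{cyl}
\int\frac{\omega^4}{\bar r^2}=\Theta(R_2)+2\int_{R_1}^{R_2}\Theta(R)\frac{dR}R\le CT,\qquad\int\frac{\omega^4}{\bar r}\le4R_2 .
\end{equation}
The first variation formula for the field $\omega^4(\bar r^{-2}-R_2^{-2})_+(x-p)$ gives
\[
2\Theta(R_1)-2\Theta(R_2)+2\int_{\{R_1<r<R_2\}}\frac{\omega^4h^2}{r^4}\le\int\frac{|\nabla\omega^4|+C\omega^4}{\bar r}.
\]
Therefore
\begin{equation}
\label{mono}
2+\int_{\{R_1<r<R_2\}}\frac{\omega^4h^2}{r^4}\le\frac CT\,I+o(1),\qquad\text{where}\quad I=\int\frac{\omega^3|\nabla f|}{\bar r}.
\end{equation}
By \eqref{OT}, \eqref{cyl} and the Cauchy-Schwarz inequality, $I\le CT$. So the left side of \eqref{mono} is bounded. We use this to prove that $I=o(T)$, which contradicts \eqref{mono}.

\emph{Step 2: cutting off the concentrated curvature.} Let $\Lambda=T^{1/8}$ and $r'=\min\{r,\frac12\}$, and put
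\[
\chi=\min\{\log_+(kr'/\Lambda),\ \log\Lambda\}.
\]
On $E=\{\Lambda<kr'<\Lambda^2\}$ we have $\nabla\chi=\nabla\log k+\nabla\log r'$ and $1/r'\le k$. Almost everywhere else $\nabla\chi=0$. By Lemma \ref{logk},
\[
\int_\Sigma|\nabla\chi|^2\le C\log\Lambda\int_\Sigma k^2+C\int_{\Sigma\cap E}k\,|\nabla\chi|,
\qquad\text{so}\qquad\int_\Sigma|\nabla\chi|^2\le CT\log\Lambda.
\]
In the ball case the same argument applies to $x\mapsto\chi(x^*)$, because $r'(x^*)$ is constant for $|x|\le\frac23$.

Let $\eta$ be a function of $r$ with values in $[0,1]$, supported in $[R_1,R_2]$, equal to $1$ on $[2R_1,R_2/2]$, and with $|\nabla\eta|\le2/r$. (If $4R_1>R_2$, take $\eta=0$.) Define
\[
\varphi=\omega^2\eta\,(1-\chi/\log\Lambda).
\]
Then $kr\le\Lambda^2$ on the support of $\varphi$. Since $\int|\nabla\omega|^2\le C/T$ and $\int\omega^4|\nabla\eta|^2\le C$, we have
\begin{equation}
\label{dphi}
\int|\nabla\varphi|^2\le CT/\log T.
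\end{equation}

\emph{Step 3: the remaining curvature is small.} The function $h$ is $C^{1,1}$ on $\Sh$, with $\nabla h=-A\big((x-p)^\top\big)+O(r^2)$. Also $|(x-p)^\top|^2\ge r^2-h^2-Cr^4$. Using the Codazzi equation and the bounds on $H$ and $\nabla H$, we obtain for small $r$
\[
k^2r^2\le C\big(|\nabla h|^2+k^2h^2+r^2\big),\qquad|\Delta h|\le C\big(k^2|h|+1+kr\big).
\]
Integration by parts, together with $|h|\le r$ and $kr\le\Lambda^2$, gives
\[
\int\frac{\varphi^2|\nabla h|^2}{r^2}\le2\int\frac{\varphi^2|h||\Delta h|}{r^2}+4\int h^2\Big|\nabla\frac\varphi r\Big|^2
\le C\int|\nabla\varphi|^2+C\Lambda^4\int\varphi^2\Big(\frac{h^2}{r^4}+1\Big).
\]
Hence $\int\varphi^2(k^2+1)$ obeys the same bound. The last integral is bounded by Step 1, and $\Lambda^4=T^{1/2}$. We apply Proposition \ref{energy}, in the ball case to both halves of $\Sh$, and use \eqref{dphi}. The result is
\begin{equation}
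\label{small}
\int\varphi^2|\nabla f|^2\le CT/\log T.
\end{equation}

\emph{Step 4: the estimate of $I$.} We split the domain of integration into three parts. On the part where $r\le2R_1$ or $r\ge R_2/2$, the integral of $\omega^4/\bar r^2$ is bounded, so the contribution to $I$ is $O(\sqrt T)$. On the part where $kr\ge\Lambda$, the integral of $r^{-2}$ is at most $CT/\Lambda^2$, so the contribution is $O(T/\Lambda)$. On the remaining part $\varphi=\omega^2$. By H\"older's inequality, \eqref{OT}, \eqref{cyl} and \eqref{small}, its contribution is at most
\[
\Big(\int\frac{\omega^4}{\bar r^2}\Big)^{1/2}\Big(\int\varphi^2|\nabla f|^2\Big)^{1/4}\Big(\int|\nabla f|^2\Big)^{1/4}\le\frac{CT}{(\log T)^{1/4}}.
\]
Thus $I=o(T)$.
\end{proof}

\section{The region of high curvature}
\label{S:cap}

We will cut off the region of high curvature by a logarithm of the intrinsic distance. Measuring the distance from single points would lose a constant factor, so we measure it from pieces of the necks.

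\subsection*{Cores}

\begin{defn}
A \emph{core} $\Omega\subset\Sigma$ is either a point, or a nonempty compact domain whose relative boundary $\Gamma$ consists of finitely many disjoint smooth curves, closed or ending transversally on $\partial\Sigma$. For a point we set $\ell(\Omega)=0$ and $\vartheta(\Omega)=2\pi$. For a domain we let $\ell(\Omega)$ be the length of $\Gamma$ and set
\[
\vartheta(\Omega)=\int_\Gamma(\kappa_g)_++\sum_j\big|\theta_j-\tfrac\pi2\big|.
\]
Here $\kappa_g$ is the geodesic curvature of $\Gamma$ as the boundary of $\Omega$, and the $\theta_j$ are the angles at which $\Gamma$ meets $\partial\Sigma$.
\end{defn}

\begin{lemma}[Existence of cores]
\label{core}
There are $C_1,\rho_0>0$, depending only on $M$ and $\eps$, with the following property. If $\rho\le\rho_0$ and $k(x)\ge1/\rho$, then $D=D_{C_1\rho}(x)$ satisfies $\int_Dk^2\ge1$ and contains a core $\Omega$ with
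\[
\ell(\Omega)\le C_1\rho,\qquad\vartheta(\Omega)\le\int_\Omega k^2+\eps\int_Dk^2 .
\]
\end{lemma}

\begin{proof}
Suppose that the conclusion fails with $C_1=j$ for $\Sigma_j$, $x_j$ and $\rho_j\le j^{-2}$. Then $\int_Dk^2\le2\pi/\eps$, since otherwise a point would do. Let $x_j'$ maximize $k(\cdot)\big(j\rho_j-d_{\Sigma_j}(\cdot,x_j)\big)$ and put $k_j=k(x_j')$. Then $k_j\ge1/\rho_j$, and $k\le2k_j$ on $D_{j/(2k_j)}(x_j')\subset D$.

After dilation by $k_j$, a subsequence converges smoothly, in the pointed intrinsic sense, to a complete, connected, nonflat minimal immersion $P$ of finite total curvature. Either $P$ has no boundary, or it lies in a half-space and meets the boundary plane orthogonally. Let $\widehat P$ be $P$ in the first case and its double by reflection in the second. By \cite{Os,JM}, $\widehat P$ has finite topology and $\int_{\widehat P}k^2\ge4\pi$. Moreover each end is a multigraph of finite multiplicity over the exterior of a disc, with slope tending to zero.

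We claim that $\widehat P$ has at least two ends. As a limit of embeddings, $P$ has no transverse interior self-intersections. Nor can two sheets of $\widehat P$ cross transversally along a curve in the mirror plane, since both are orthogonal to that plane. Write an end as the graph of $u(r,\theta)$ with $\theta\in\R/2\pi n\mathbb Z$. The function $u(r,\theta+2\pi)-u(r,\theta)$ solves a linear elliptic equation and has mean zero on every circle. Unless it vanishes identically, it has a curve of regular zeros, which would be a transverse self-intersection. So $u$ is single valued, and $u=a\log r+a'+o(1)$ by \cite{Sch}. If this were the only end, its flux would vanish, giving $a=0$. The maximum principle would then make $\widehat P$ flat. This proves the claim.

Hence $\widehat P$ has nonpositive Euler characteristic. Let $\widehat\Omega$ be the part of $\widehat P$ in a large ball, centered on the mirror plane if there is one. Its boundary has positive geodesic curvature, and the Gauss-Bonnet theorem gives $\int_{\partial\widehat\Omega}\kappa_g\le\int_{\widehat\Omega}k^2$. By symmetry $\partial\widehat\Omega$ meets $\partial P$ orthogonally. So $\Omega_\infty=\widehat\Omega\cap P$ satisfies $\vartheta(\Omega_\infty)\le\int_{\Omega_\infty}k^2$, and $\int_{\Omega_\infty}k^2>\pi$. For large $j$ the corresponding domain in $\Sigma_j$ has all the required properties, a contradiction.
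\end{proof}

\subsection*{The cutoff function}

We return to the sequence \eqref{seq} and set
\[
\rho=e^{-(1-3\eps)T},\qquad S=\{x\in\Sigma:k(x)\ge1/\rho\},\qquad G=\{x\in\Sigma:d_\Sigma(x,S)>\rho\}.
\]

\begin{prop}[Upper bound for the capacity]
\label{cap}
The set $S$ is covered by at most $CT$ balls of radius $C\rho$. There is a Lipschitz function $\psi:\Sigma\to[0,1]$ with support in $G$ such that $|\nabla\psi|\le1/\rho$ and
\begin{enumerate}[(i)]
\item $\displaystyle\int_\Sigma|\nabla\psi|^2\le\frac{2\pi(1+\eps)\beta+C|\Sigma|}{(1-3\eps)T}+o(1)$,
\item $\displaystyle\int_{\{\psi<1/T\}}|\nabla\psi|^2\to0$, and
\item $\displaystyle\int(1-\psi^2)\,d\mm\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
If $S$ is empty, take $\psi=1$. Otherwise choose a maximal set of points $x_i\in S$ at mutual intrinsic distance at least $2C_1\rho$. The balls $D_{C_1\rho}(x_i)$ are disjoint, so there are at most $\int k^2\le CT$ of them. Let $\Omega$ be the union of the cores $\Omega_i$ given by Lemma \ref{core}, and let $d$ be the intrinsic distance to $\Omega$. Then $d\le3C_1\rho$ on $S$.

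We estimate the level sets of $d$ by the classical method of parallels of Fiala \cite{Fi}. Every point of $\Sigma\setminus\Omega$ is reached by a shortest geodesic from $\Omega$. This geodesic leaves a boundary curve orthogonally, or leaves a corner within a sector of angle at most $|\theta_j-\frac\pi2|$, or leaves a one-point core. While it minimizes, the Jacobian $J\ge0$ of the normal exponential map satisfies $J''=-KJ\le(k^2+C)J$. Hence
\[
J(t)\le J(0)+tJ'(0)_++t\int_0^t(k^2+C)J .
\]
Let $L(t)$ be the integral of $J(t)$ over the geodesics which minimize beyond time $t$, so that $L(t)\,dt$ is the pushforward by $d$ of the area on $\Sigma\setminus\Omega$. Then
\begin{equation}
\label{length}
L(t)\le\sum_i\ell(\Omega_i)+t\Big(\sum_i\vartheta(\Omega_i)+\int_{\Sigma\setminus\Omega}(k^2+C)\Big)\le CT\rho+\mathcal Kt,
\end{equation}
where $\mathcal K=2\pi(1+\eps)\beta+C|\Sigma|\le CT$, by Lemma \ref{core} and \eqref{known}.

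Put $\rho_1=(3C_1+2)\rho$ and $T_1=\log\frac1{T\rho_1}=(1-3\eps+o(1))T$, and define
\[
\psi=\min\{1,\ T_1^{-1}\log_+(d/\rho_1)\}.
\]
For $0<s\le1$, the bound \eqref{length} gives
\[
\int_{\{\psi<s\}}|\nabla\psi|^2\le\frac{s\mathcal K}{T_1}+\frac{CT}{T_1^2},
\]
which proves (i) and (ii). By \eqref{ratio} and \eqref{length}, the set $\{\psi<1\}=\{d<1/T\}$ has area $O(T^2\rho^2+\rho+1/T)=o(1)$. Now (iii) follows from \eqref{trace}, (i) and the Cauchy-Schwarz inequality.
\end{proof}

\section{The separation of the sheets}
\label{S:sep}

\subsection*{The separation function}

Let $x\in G$, and let $y\in\Sigma$ have $t=d_\Sigma(x,y)\in(0,\rho/2]$. A shortest path from $x$ to $y$ has curvature at most $2/\rho$ in $\R^N$. Therefore
\begin{equation}
\label{chord}
|y-x|\ge t/2,\qquad|\ip{y-x}{\nu(x)}|\le t^2/\rho,\qquad|Z(x,y)|\le8/\rho .
\end{equation}
For $x\in G$ we define
\[
v(x)=\min\{d_M(x,y):y\in\Sigma,\ d_\Sigma(x,y)\ge\rho/2\}>0.
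\]
We also put $v_0=3e^{-(1-2\eps)T}$, so that $v_0/\rho=3e^{-\eps T}$.

\begin{prop}[Most points have a nearby sheet]
\label{thin}
Let $\mathcal G$ be the set of points $x\in G$ in the support of $\mm$ with $v(x)\le v_0$. Then $\mm(\Sigma\setminus\mathcal G)\to0$.
\end{prop}

\begin{proof}
By Proposition \ref{spread} and Proposition \ref{cap}(iii), it suffices to consider $x\in G$ in the support of $\mm$ with $F(x)\ge e^{(1-2\eps)T}$. Such a point lies in $W$, so it has a contact point $y$ with $|y-x|\le2/F(x)$. In the ball case $x\in\partial\Sigma$, so $\gamma=0$ in \eqref{inv}, and we may take $y\in\Sigma$. Since $F(x)>8/\rho$, \eqref{chord} shows that $d_\Sigma(x,y)>\rho/2$. Hence $v(x)\le d_M(x,y)\le v_0$.
\end{proof}

\begin{lemma}[The separation is a supersolution]
\label{super}
The set $V=\{x\in G:v<\rho/8\}$ is open, and $v$ is locally semiconcave on it. Let $\kappa=0$ in the ball case and $\kappa=2$ in the closed case. With $\sigma=|\nabla v|\le1$ we have, almost everywhere on $V$,
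\[
\Delta\log v\le-\Big(\frac1{1+\sigma^2}-Cv^2\Big)\frac{\sigma^2}{v^2}-\kappa .
\]
In the ball case the lower limit of $\ip{x}{\nabla\log v}$ at a point $x\in V\cap\partial\Sigma$ is nonnegative, and it is at least $1-v/\rho$ if $B_\rho(x)\cap S=\emptyset$.
\end{lemma}

\begin{proof}
By \eqref{chord}, points at intrinsic distance between $\rho/4$ and $\rho/2$ from a point of $G$ are at extrinsic distance at least $\rho/8$ from it. So near any $x_0\in G$, the function $\min\{v,\rho/8\}$ is the truncated distance in $M$ to the fixed compact set $\Sigma\setminus D_{3\rho/8}(x_0)$. This proves the first assertion. It also shows that a point $y$ realizing $v(x)$, for $x\in V$, is a local minimum of $d_M(x,\cdot)$ on $\Sigma$. In the ball case $y\notin\partial\Sigma$, since otherwise moving in the direction $-y$ would decrease the distance.

The segment from $x$ to $y$ thus meets $\Sigma$ orthogonally at $y$. Let $\zeta$ be its unit tangent, and identify the tangent spaces along it by parallel transport. Suppose that $v$ is twice differentiable at $x$. There are orthonormal bases $e_1,e_2$ of $T_x\Sigma$ and $e_1',e_2'$ of $T_y\Sigma$ with
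\[
e_1=e_1',\qquad e_2=\tau e_2'+\sigma\zeta,\qquad\tau=\sqrt{1-\sigma^2}.
\]
Move $x$ with velocity $e_i$ and $y$ with velocity $\frac{1+\tau}2e_i'$, interpolating linearly along the segment, and add the two second variations of energy. The endpoint terms cancel by minimality. The curvature terms give the average of $\Ric(\zeta,\zeta)$ up to $O(\sigma^2)$. Hence
\[
\Delta\frac{v^2}2\le\sum_i\Big|e_i-\frac{1+\tau}2e_i'\Big|^2-v^2(\kappa-C\sigma^2)=\frac{(1-\tau)(3+\tau)}2-v^2(\kappa-C\sigma^2).
\]
The differential inequality follows, because $v^2\Delta\log v=\Delta\frac{v^2}2-2\sigma^2$ and
\[
\frac{(1-\tau)(3+\tau)}2-2\sigma^2=-\frac{1+3\tau}{2+2\tau}\,\sigma^2\le-\frac{\sigma^2}{1+\sigma^2}.
\]

At $x\in V\cap\partial\Sigma$, every limit of $\ip x{\nabla\log v}$ has the form
\[
\frac{\ip x{x-y}}{v^2}=1+\frac{\ip y{x-y}}{v^2},
\]
where $y$ realizes $v(x)$. The left side is nonnegative. Write $h_0(y)=\ip y{\nu(y)}$, so that $|\ip y{x-y}|=v|h_0(y)|$. We need only consider the case $\ip y{x-y}<0$. The identity $1-|y|^2=v^2+2\ip y{x-y}$ then gives $1-|y|^2\le v^2$ and $|h_0(y)|\le v/2$.

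Suppose that $B_\rho(x)\cap S=\emptyset$, and follow the unit speed gradient line of $|\cdot|^2$ on $\Sigma$ from $y$. For time at most $v^2$ it stays in $B_\rho(x)$, where $|\nabla h_0|\le1/\rho$. Along it $|h_0|\le v$, so $|\cdot|^2$ increases at rate at least $1$. The line therefore reaches $\partial\Sigma$, where $h_0=0$, within time $v^2$. Hence $|h_0(y)|\le v^2/\rho$, which gives the last assertion.
\end{proof}

\subsection*{Two estimates for the area}

\begin{prop}[The matching inequality]
\label{balance}
Along any sequence satisfying \eqref{seq} we have $|\Sigma|\le\pi\beta/T+o(1)$.
\end{prop}

\begin{proof}
Let $\chi$ be a nonincreasing Lipschitz function of $v$, equal to $1$ for $v\le v_0$ and to $0$ for $v\ge2v_0$. We apply \eqref{green} to $u=-\log v$ with the test function $\psi^2\chi$. The term containing $\nabla\chi$ has a favorable sign, and we drop it.

In the ball case the points of $\partial\Sigma$ within extrinsic distance $\rho$ of $S$ have total length $O(T^2\rho)=o(1)$. This follows from the covering in Proposition \ref{cap}, from \eqref{ratio}, and from \eqref{trace} applied to a cutoff function for each ball. Since also $\mm(\Sigma)v_0/\rho\to0$, Lemma \ref{super} gives in both cases
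\begin{equation}
\label{test}
\int\psi^2\chi\,d\mm-o(1)\le\int_\Sigma\chi\Big(2\psi|\nabla\psi|\frac\sigma v-a\psi^2\frac{\sigma^2}{v^2}\Big),\qquad a=\frac1{1+\sigma^2}-Cv^2\ge\frac13 .
\end{equation}
The left side is $2|\Sigma|-o(1)$, by Propositions \ref{cap}(iii) and \ref{thin}.

The expression in parentheses is at most $|\nabla\psi|^2/a$. So it is at most $(1+o(1))|\nabla\psi|^2$ where $\sigma<1/T$, and at most $3|\nabla\psi|^2$ where $\psi<1/T$. Everywhere else on the support of $\chi$ it is negative, because $v|\nabla\psi|\le6e^{-\eps T}$. Parts (i) and (ii) of Proposition \ref{cap} now turn \eqref{test} into
\[
2|\Sigma|\le\frac{2\pi(1+\eps)\beta+C|\Sigma|}{(1-3\eps)T}+o(1).
\]
The term $C|\Sigma|/T$ can be absorbed on the left. Since $\beta/T$ is bounded and $\eps$ is arbitrary, the result follows.
\end{proof}

Let $\alpha=2\pi$ if $M=\B^3$ and $\alpha=8\pi$ if $M=\Sph^3$, which is twice the area of the equator. For other $M$ we set $\alpha=0$. In the ball, the vector field in the next proof is the one used for area bounds in \cite{Br1,Vo}.

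\begin{prop}[Two sheets double the area]
\label{double}
Let $M$ be $\B^3$ or $\Sph^3$. Along any sequence satisfying \eqref{seq} we have $\liminf|\Sigma|\ge\alpha$. If $|\Sigma|\to\alpha$, then after rotations the surfaces converge as varifolds to the equator with multiplicity two.
\end{prop}

\begin{proof}
Let $x\in\mathcal G$, let $y_0$ realize $v(x)$, and put $R=\sqrt{v_0\rho}$. By \eqref{chord}, $x$ and $y_0$ lie in different components of $\Sigma\cap B_R(x)$. They also lie in different components of $\Sh\cap B_R(x)$: in the ball case $|x|=1$, so inversion maps $B_R(x)\setminus\B^3$ into $B_R(x)$. As $v_0/R\to0$, monotonicity applied to each component gives $|\Sh\cap B_R(x)|\ge(2\pi-o(1))R^2$. In the ball case it follows that $|\Sigma\cap B_R(x)|\ge(\pi-o(1))R^2$.

Let $X(y)$ be the part of $2(y-x)/\max\{|y-x|,R\}^2$ tangent to $\Sigma$, and let $\mathcal D=4\ip{y-x}{\nu(y)}^2/|y-x|^4$. In the ball, $\dv X$ equals $4/R^2$ in $B_R(x)$ and $\mathcal D$ outside, while $\ip Xy\le1$ on $\partial\Sigma$. In the sphere, $\dv X$ is at least $4/R^2-2$ in $B_R(x)$ and equals $\mathcal D-1$ outside. In both cases the divergence theorem gives, uniformly for $x\in\mathcal G$,
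\[
|\Sigma|\ge\alpha+c\int_\Sigma\ip{y-x}{\nu(y)}^2\,dy-o(1).
\]
This proves the first claim.

Suppose that $|\Sigma|\to\alpha$. Integrating in $x$ and using Proposition \ref{thin}, we find points $y\in\Sigma$ with $\int\ip{y-x}{\nu(y)}^2d\mm(x)\to0$. After a rotation $\nu(y)$ is a fixed unit vector $e$. The function $u=\ip xe$ satisfies $\int u\,d\mm=0$ and $\int_\Sigma|\nabla u|^2=\int u^2d\mm$. Hence $\int u^2d\mm\to0$, and $\int_\Sigma(u^2+|\nabla u|^2)\to0$ by \eqref{poinc}.

Every limit varifold is therefore supported on the equator $M\cap e^\perp$ and tangent to it. By the constancy theorem it has constant density on the interior of the equator. In the ball it has no mass on the boundary circle, as one sees from the first variation along $(1-|x|^2)x$. Its mass is $\alpha$, so the density is two.
\end{proof}

\section{The main theorem}
\label{S:main}

\subsection*{Statement and proof}

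\begin{theorem}[Main Theorem]
\label{main}
Let $M$ be as in Section \ref{S:not} and let $\eps>0$. There is $C=C(M,\eps)$ such that every surface $\Sigma\subset M$ as in Section \ref{S:not} satisfies
\begin{equation}
\label{final}
T(\Sigma)\le\Big(\frac\pi{\max\{|\Sigma|,\alpha\}}+\eps\Big)\beta+C .
\end{equation}
Moreover:
\begin{enumerate}[(i)]
\item $|A|\le e^T$, and $\Sigma$ is a single graph within distance $ce^{-T}$ of each of its points.
\item Both components of $M\setminus\Sigma$ have volume at least $c|\Sigma|e^{-T}$.
\item If $M$ is $\B^3$ or $\Sph^3$, then a sequence with $\beta\to\infty$ and $T/\beta\to\pi/\alpha$ converges as varifolds, after rotations, to the equator with multiplicity two.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $a=\max\{|\Sigma|,\alpha\}$, so that $a\ge c$ by \eqref{known}. If \eqref{final} fails for every $C$, there is a sequence with $T-(\pi/a+\eps)\beta\to\infty$. It satisfies \eqref{seq} with $C_0=1/\eps$. Propositions \ref{balance} and \ref{double} give
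\[
a\le\frac{\pi\beta}T+o(1)\le\frac a{1+\eps a/\pi}+o(1),
\]
which contradicts $a\ge c$.

Item (i) follows from Definition \ref{deff} and Lemma \ref{graph}. By the same lemma there are at least $c|\Sigma|e^{2T}$ disjoint balls of radius $ce^{-T}$ centered on $\Sigma$, each containing volume at least $ce^{-3T}$ on either side of $\Sh$. This gives (ii), after inverting the parts outside $\B^3$ in the ball case. In the situation of (iii), Propositions \ref{balance} and \ref{double} show that $|\Sigma|\to\alpha$, and the second part of Proposition \ref{double} applies.
\end{proof}

Since $\pi/\alpha$ equals $\frac12$ for $\B^3$ and $\frac18$ for $\Sph^3$, and $\beta=2g$ in the closed case, this proves the estimates and the convergence statement of Theorem \ref{intro}.

\subsection*{Sharpness of the exponents}

Optimality follows from the sizes of the bridges in known constructions. At the waist of a bridge the curvature is comparable to the reciprocal of the waist radius.

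For every large $n$, Folha-Pacard-Zolotareva \cite{FPZ} construct an embedded free boundary minimal surface in $\B^3$ with genus zero and $n$ boundary components. It consists of two discs joined by $n$ half-catenoidal bridges of waist $e^{-n/2+O(\log n)}$. (Compare the area deficit for this family computed by Chen-Osting \cite{CO}.) Thus $\log\sup|A|\ge(\frac12-o(1))n$, and the constant $\frac12$ is optimal.

For every even $n$ and all sufficiently large $m$, the constructions of \cite{Kap,KM} give a doubling of the equator in $\Sph^3$ with $m$ bridges on each of $n$ parallel circles. Its genus is $nm-1$, and its waists are $\exp(-\frac m{2q}+O(\log m))$. The number $q=q(n)$ is determined by the rotationally invariant model of the construction. This is a positive, bounded, even solution of $\phi''+2\sech^2(s)\,\phi=0$ on $\R$ minus $n$ points, at each of which $y=\phi'/\phi$ jumps from $-q$ to $q$. Between the jumps $y'=-y^2-2\sech^2s$, so $|y|\le q$ and
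\[
2nq=4+\int_\R y^2 .
\]
Beyond the last jump $s_n$ we have $y=2/\sinh2s$. Hence $s_n\le1/q$ and $\int_{s_n}^\infty y^2\le q$, which gives $\int_\R y^2\le4q$. It follows that $nq\to2$ as $n\to\infty$. Letting first $m$ and then $n$ tend to infinity, we obtain $g^{-1}\log\sup|A|\to\frac14$. So the constant $\frac14$ is optimal as well.

\begin{remark}
The surfaces of \cite{KW} have $\beta=2(m-1)$ and area tending to $3\pi$. For them \eqref{final} gives $T\le(\frac23+o(1))m$, while their waists give $T\ge(\frac12-o(1))m$. Exponential growth is therefore the correct order also among surfaces with connected boundary. We have not determined the best exponent in that class.
\end{remark}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{And} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

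\bibitem{ALM} B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

\bibitem{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{Br1} S. Brendle, \emph{A sharp bound for the area of minimal surfaces in the unit ball}, Geom. Funct. Anal. 22 (2012).

\bibitem{Br2} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. 211 (2013).

\bibitem{CFS} A. Carlotto, G. Franz and M. B. Schulz, \emph{Free boundary minimal surfaces with connected boundary and arbitrary genus}, Camb. J. Math. 10 (2022).

\bibitem{CO} H. Chen and B. Osting, \emph{A spectral zoo of genus-zero free boundary minimal surfaces with many boundary components}, arXiv:2611.31936.

\bibitem{CG} O. Chodosh and M. Gianocca, preprint (2026), as cited in \cite{PZ} and \cite{CO}.

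\bibitem{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985).

\bibitem{CW} H. I. Choi and A. N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. 18 (1983).

\bibitem{CKMR} P. Collin, R. Kusner, W. H. Meeks III and H. Rosenberg, \emph{The topology, geometry and conformal structure of properly embedded minimal surfaces}, J. Differential Geom. 67 (2004).

\bibitem{Fi} F. Fiala, \emph{Le probl\`eme des isop\'erim\`etres sur les surfaces ouvertes \`a courbure positive}, Comment. Math. Helv. 13 (1941).

\bibitem{FPZ} A. Folha, F. Pacard and T. Zolotareva, \emph{Free boundary minimal surfaces in the unit 3-ball}, Manuscripta Math. 154 (2017).

\bibitem{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).

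\bibitem{FL} A. Fraser and M. M.-C. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. 96 (2014).

\bibitem{JM} L. P. Jorge and W. H. Meeks III, \emph{The topology of complete minimal surfaces of finite total Gaussian curvature}, Topology 22 (1983).

\bibitem{Kap} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. 106 (2017).

\bibitem{KM} N. Kapouleas and P. McGrath, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, II}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{KW} N. Kapouleas and D. Wiygul, \emph{Free boundary minimal surfaces with connected boundary in the $3$-ball by tripling the equatorial disc}, J. Differential Geom. 123 (2023); arXiv:1711.00818.

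\bibitem{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. 132 (2010).

\bibitem{KKMS} M. Karpukhin, R. Kusner, P. McGrath and D. Stern, \emph{Embedded minimal surfaces in $\Sph^3$ and $\B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.

\bibitem{KMS} M. Karpukhin, P. McGrath and D. Stern, \emph{Large topology asymptotics for spectrally extremal minimal surfaces in $\B^3$ and $\Sph^3$}, preprint (2025).

\bibitem{Os} R. Osserman, \emph{A survey of minimal surfaces}, 2nd ed., Dover, 1986.

\bibitem{PZ} D. Parise and J. J. Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem{Sch} R. Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. 18 (1983).

\bibitem{Vo} A. Volkmann, \emph{A monotonicity formula for free boundary surfaces with respect to the unit ball}, Comm. Anal. Geom. 24 (2016).

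\bibitem{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa 7 (1980).

\end{thebibliography}

\end{document}
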